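# The largest singularity index in generic families of oscillatory integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Arnold's problem of computing, for every $l$, the largest singularity index $\beta_l$ that cannot be avoided in $l$-parameter families of oscillatory integrals. If $k$ is the largest integer with $k(k+1)/2\le l$, then $\beta_l=k/6$, with exactly eight exceptions. Five of them occur in Arnold's table for $l\le 10$. The others are $\beta_{13}=11/16$, $\beta_{14}=17/24$ and $\beta_{20}=27/32$. The proof bounds the codimension of the set of germs whose reduced Bernstein–Sato polynomial has a large root.

## Introduction

In [1] Arnold measured the intensity of short waves at a caustic by the *singularity index*. Let $f$ be a smooth real function of $n$ variables with a critical point of finite multiplicity. For amplitudes $\varphi$ supported near this point, $\int e^{i\lambda f}\varphi\,dx$ has, up to a phase factor, an asymptotic expansion in terms $\lambda^{-a}(\log\lambda)^j$. The singularity index is $n/2-a$, where $a$ is the least exponent occurring for amplitudes with arbitrarily small support.

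Let $\beta_l(n)$ be the least number that bounds the indices of all critical points in a generic $l$-parameter family, and put $\beta_l=\sup_n\beta_l(n)$. The classification of critical points gives $\beta_l$ for $l\le10$ [1, 2]. In [3, Chapter 6] the calculation of all the $\beta_l$ is posed as a hard problem, together with the conjectures $\beta_l\sim\sqrt{2l}/6$ and $\beta_{k(k+1)/2}=k/6$. We determine the whole sequence.

**Theorem.** *We have $\beta_l=\frac16\left\lfloor\frac{\sqrt{8l+1}-1}{2}\right\rfloor$, except in the following cases.*

| $l$ | 2 | 4 | 5 | 8 | 9 | 13 | 14 | 20 |
|---|---|---|---|---|---|---|---|---|
| $\beta_l$ | 1/4 | 3/8 | 5/12 | 13/24 | 9/16 | 11/16 | 17/24 | 27/32 |

We quote the values for $l<10$ and prove the others. The two conjectures are special cases. They leave an interval of length $1/6$ for $\beta_l$ at each non-triangular $l$, and most of our work goes into removing this uncertainty.

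The real index is not semicontinuous [14] and can differ from its complex counterpart (see [5]). For upper bounds we therefore use the largest root of the reduced Bernstein–Sato polynomial. Mustață and Popa [10] proved its semicontinuity for arbitrary singularities, so we may degenerate to non-isolated ones. Such degenerations, combined with the Thom–Sebastiani formula, are also used by Park [11]. The closest earlier codimension estimate is Varchenko's [15], which requires knowledge of the spectrum. Estimates for generic cubic phases were obtained by Gressman [4].

The paper is organized as follows. In §1 we collect facts on minimal exponents. In §2 and §3 we count the conditions imposed on the cubic part of a germ and on its higher order terms. In §4 we add the two counts. In §5 we return to real phases and show that the bounds are attained. Two questions are stated in §6, and Appendix A contains the numerical verifications.

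## 1. Notations and minimal exponents

We work over $\mathbb C$ until §5. We write $P_d(k)$ for the forms of degree $d$ in $k$ variables. We put $P_{\ge d}(k)=\bigoplus_{i=d}^DP_i(k)$, where $D$ is fixed and at least six times the number of variables. Let
$$T(r)=\tfrac12r(r+1),\qquad S(r)=\tfrac16r(r+1)(r+2).$$
The singular locus of a form is taken in affine space, and the form is *smooth* if this locus is $\{0\}$.

The *minimal exponent* $\alpha_p(f)$ is the negative of the largest root of $b_{f,p}(s)/(s+1)$, where $b_{f,p}$ is the local Bernstein–Sato polynomial. It is $\infty$ unless $p$ is a singular point of $f=0$, and we set $\alpha_p(0)=0$. For $f$ in $n$ variables we write
$$\alpha(f)=\alpha_0(f),\qquad \gamma(f)=3n-6\alpha(f).$$

**(1.1)** The log canonical threshold is $\min(\alpha,1)$. We also use the following results.

(a) Restriction to a smooth subvariety through $p$ does not increase $\alpha_p$ [10, Theorem E].

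(b) For polynomials of bounded degree, $\{(f,p):\alpha_p(f)<a\}$ is Zariski closed [10, Theorem E].

(c) $\alpha(f(x)+g(y))=\alpha(f)+\alpha(g)$ [12]. In particular, adding squares of new variables does not change $\gamma$.

(d) If $F$ is a form and $H$ a general hyperplane through $0$, then $\alpha_p(F|_H)=\alpha_p(F)$ for all $p\in H\setminus\{0\}$. This is generic restriction for Hodge ideals [9, §13] combined with [10, Corollary C]. At non-reduced points one uses multiplier ideals [6, §9.5].

Give rational weights of any sign to the variables. By (b), $\alpha(f)$ is at least the minimal exponent of the part of $f$ of lowest weight. Also by (b), $\alpha_p(F)\ge\alpha(F)$ if $F$ is quasi-homogeneous with positive weights. The next result is well known.

**(1.2) Proposition.** *If $F\neq0$ is quasi-homogeneous of weight $1$ for positive weights $q_i$, then*
$$\alpha(F)\ge\min\Big(\sum q_i,\ \min_{p\ne0}\alpha_p(F)\Big).$$

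*Proof.* Let $c(s)$ be the least common multiple of the reduced local Bernstein–Sato polynomials at the points $p\ne0$. The class $u$ of $(s+1)c(s)F^s$ in $\mathcal D[s]F^s/\mathcal D[s]F^{s+1}$ generates a submodule $N$ supported at $0$. We have $N=\mathcal Du$, because $su=\sum q_ix_i\partial_iu$.

By Kashiwara's equivalence, $s$ has the same minimal polynomial on $N$ and on $N/\sum\partial_iN$. This quotient is spanned by the $x^\nu u$, and in it
$$0=\sum_i q_i\partial_ix_ix^\nu u=\Big(s+\sum_i q_i(\nu_i+1)\Big)x^\nu u .$$
So $b_F$ divides the product of $(s+1)c(s)$ and a polynomial whose roots are at most $-\sum q_i$. Q.E.D.

By Bertini's theorem and (a), a cubic $C$ in $r$ variables satisfies $\alpha(C)\ge(r-\dim\operatorname{Sing}C)/3$.

**(1.3) Example.** Proposition (1.2) gives the following bounds, each equal to the sum of the weights.

| polynomial | $\alpha\ge$ | $\alpha_p$ at singular $p\ne0$ |
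|---|---|---|
| $z(x_1^2+x_2^2)+x_1w^2+z^d$, $d=4,5$ | $(5+1/d)/4$ | $3/2$ |
| $zx_1x_2+x_1w^2+wx_2^2+z^4$ | $13/10$ | $3/2$ |
| $F_{14}=zx^2+y^3+w^3+z^4$ | $31/24$ | none |
| $F_{20}=z(x_1^2+x_2^2)+x_1w^2+wy^2+z^4$ | $53/32$ | $7/4$ |
| $x^2y+y^2z^2+xz^3$ | $6/7$ | $1$ |
| $x^2y+y^2z^2+z^5$ | $17/20$ | $1$ |
| $x^2y+y^5+z^4$ | $17/20$ | none |
| $x^2y+y^4+xz^3$ | $5/6$ | none |

The exponent matrices are invertible, so every monomial vanishes at a critical point. One finds that the singular points $p\neq0$ have transversal type $A_3$ for $F_{20}$ and $A_1$ otherwise. We call $F_{13}$ the first polynomial with $d=4$.

A *cone* will mean a closed subset of a vector space that is invariant under a linear $\mathbb C^*$-action with positive weights. The empty set has codimension $\infty$.

**(1.4) Lemma.** *(a) If $Z\subset V$ is a cone and $W$ a linear subspace, then $\operatorname{codim}_VZ\ge\operatorname{codim}_W(Z\cap W)$.*

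*(b) In a closed family of cones over an irreducible base, the codimension of the general member is at least that of any member.*

*Proof.* Every component of a cone contains $0$. Apply at $0$ the dimension inequality for intersections and the semicontinuity of fibre dimension. Q.E.D.

## 2. Forms with points of small minimal exponent

In this section $Y\subset P_d(k)$ is closed, irreducible and $GL_k$-invariant, and $d\ge3$.

**(2.1) Proposition.** *Let $6a\in\mathbb Z$ and $\sigma\ge1$. Assume that $\{p\in\mathbb P^{k-1}:\alpha_p(F)<a\}$ has dimension at least $\sigma-1$ for all $F\in Y$. Then there are integers $0\le t\le r\le k-\sigma$ such that, with $\rho=k-\sigma-r$,*
$$\eta:=6a-3\rho-2(r-t)\ge1,\qquad \operatorname{codim}Y\ge S(\sigma)+\tfrac12r\sigma(r+\sigma)+S(t)+\varepsilon .$$
*Here $\varepsilon=0$, except in the following cases with $d=3$.*

- *If $\eta=1$, then $\varepsilon=(t+\sigma-1)\min(\rho,3)$, increased by $1$ when $(r,t)=(2,1)$.*
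- *If $\eta=2$, $t+\sigma\ge3$ and $\rho\ge2$, then $\varepsilon=3$.*

*Proof.* Put $\delta=\sigma-1$. Choose a component $I$ of $\{(F,p):F\in Y,\ \alpha_p(F)<a\}$ that dominates $Y$ with fibres of dimension at least $\delta$. It is $GL_k$-invariant. After dehomogenizing, its fibre over a fixed $p$ is an irreducible closed set $Z$ of polynomials $g=Q+G+\cdots$ in $k-1$ variables, with $Q$ quadratic and $G$ cubic. A singularity at $p$ imposes $k$ conditions, so
$$\operatorname{codim}Y\ge\sigma+\operatorname{codim}Z,$$
where $Z$ is viewed inside the polynomials of order at least $2$ and degree at most $d$.

For general $g\in Z$, the origin lies on a smooth variety $\Sigma$ of singular points, with $\dim\Sigma\ge\delta$, along which the Hessian has constant rank $\rho$. Differentiating $dg=0$ along $\Sigma$ gives $T_0\Sigma\subset\ker Q$. Differentiating $D^2g(u,u')=0$, for sections $u,u'$ of the kernel bundle, gives $D^3g(v,u,u')=0$ for $v\in T_0\Sigma$. So there are linear coordinates $(x,y,v)\in\mathbb C^\rho\times\mathbb C^r\times\mathbb C^\delta$ in which
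$$Q=\sum x_i^2,\qquad G=\Gamma(y)+G',\qquad G'\in(x_1,\dots,x_\rho).$$

Let $t=\dim\operatorname{Sing}\Gamma$. Split $y=(y',y'')$, with $y''\in\mathbb C^t$, so that $\Gamma_0=\Gamma(y',0)$ is smooth. Giving weight $1/2$ to $x$ and $1/3$ to $y,v$, we get
$$a>\alpha(g)\ge\rho/2+\alpha(\Gamma)\ge\rho/2+(r-t)/3 .$$
Hence $\eta\ge1$.

Cubics with $t$-dimensional singular locus have codimension at least $S(t)$. Indeed, the closure of each component contains such a $\Gamma_0$, and meets $\Gamma_0+\{\text{cubics in }y''\}$ in that point only. If $(r,t,\eta)=(2,1,1)$, then $\alpha(\Gamma)<1/2$, so $\Gamma$ is a cube. This is one more condition.

The rank of $Q$ imposes $T(r+\delta)$ conditions. The existence of a $\delta$-dimensional vertex for $G|_{\ker Q}$ imposes $S(r+\delta)-S(r)-r\delta$ conditions. We have
$$\sigma+T(r+\delta)+S(r+\delta)-S(r)-r\delta=S(\sigma)+\tfrac12r\sigma(r+\sigma).$$

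It remains to bound, for $d=3$, the codimension of the cone $\{G':\alpha(Q+\Gamma+G')<a\}$. By (1.4) we may replace $\Gamma$ by $\Gamma_0$ and restrict $G'$ to a linear subspace. Let $w$ run over the $t+\delta$ variables $y'',v$.

If $\eta=1$, take $G'=\sum_w(2w^2c_w^{\mathsf T}x+w\,x^{\mathsf T}A_wx)$ with $A_w$ symmetric. Set all but one $w$ equal to zero and complete the square in $x$. This leaves $\Gamma_0-w^4c^{\mathsf T}(1+wA)^{-1}c$, and the second summand must have order greater than $6$. Thus
$$c^{\mathsf T}c=c^{\mathsf T}Ac=(Ac)^{\mathsf T}Ac=0 .$$
The locus $c=0$ has codimension $\rho$, and for $c\ne0$ the vector $Ac$ is arbitrary. So we obtain $\min(\rho,3)$ conditions for each $w$.

In the case $\eta=2$, write $Q=x_1x_2+\sum_{i>2}x_i^2$. Take $G'=x_1q+x_2q'$, with $q,q'$ quadratic forms in two of the variables $w$. Then $\alpha(qq')<1/3$, so $qq'$ is zero or a fourth power. Such pairs $(q,q')$ have codimension $3$. Q.E.D.

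Put
$$\Lambda(i)=\min\{1+T(r)+S(t):0\le t\le r,\ r+2t\ge i\}.$$

**(2.2) Corollary.** *Let $m$ be an integer with $3k-m\le6k/d$, and assume that $\gamma>m$ on $Y$. Then (2.1) applies with $\sigma=1$ and $\eta=r+2t+3-m$. In particular $\operatorname{codim}Y\ge\Lambda(m-2)$.*

*Proof.* By (1.2), each $F\in Y$ has a point $p\neq0$ with $\alpha_p(F)<(3k-m)/6$. Q.E.D.

**(2.3) Lemma.** *(a) Cubics with a multiple factor have codimension $S(k)-2k+1$.*

*(b) Cubic surfaces with singular general plane section have codimension at least $6$. If that section has a singularity other than a node, the codimension is at least $9$.*

*(c) Ternary quartics with $\alpha<2/3$ have codimension at least $5$.*

*Proof.* (a) The cubics $\ell^2\ell'$ depend on $2k-1$ parameters.

(b) Such a surface is reducible (codimension $7$) or singular along a line (codimension $6$). Along a smooth conic the transversal type is a node. So in the second assertion the equation is $zQ_1(x,y)+wQ_2(x,y)+G(x,y)$, with every combination of $Q_1,Q_2$ degenerate. Then $Q_1$ and $Q_2$ are proportional. The surface is thus a cone over a plane cubic with a non-nodal singularity, and these equations depend on $3+8=11$ parameters.

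(c) By (1.2) some $p\in\mathbb P^2$ has $\alpha_p<2/3$. A point of multiplicity at least $3$, other than an ordinary triple point, imposes $5$ conditions. Otherwise $p$ has type $A_i$ with $4\le i\le\infty$. The pairs $(F,p)$ of these types form an irreducible family of dimension $15-4$. It contains $(x+y^2)^2+xy^3$, for which $\alpha_p=7/10$, so one more condition is needed. Q.E.D.

## 3. The terms of higher order

**(3.1) Definition.** *A cubic in $h$ variables is* good *if $\alpha\ge h/3$. For $C\in P_3(k)$, let $h\ge0$ be the largest integer such that the restriction $C_0$ of $C$ to a general $h$-dimensional subspace is good, and put $\sigma=k-h$. For a real number $c$, let $\tau_c(C)$ be the codimension of the cone*
$$\{\varphi\in P_{\ge4}(k):\gamma(C+\varphi)>c\}.$$

**(3.2) Lemma.** *Let $C_0(x)$ be a good cubic in $h\ge1$ variables. Let $\ell$ be a general linear form or, if $C_0$ is smooth, any non-zero linear form. Then:*

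*(a) $\alpha(C_0+\ell z^d)\ge h/3+2/(3d)$ for $d\ge2$.*

*(b) $\alpha(C_0+\ell z^4+cz^6)\ge h/3+1/6$ for all $c\in\mathbb C$.*

*(c) $\alpha(C_0+\ell\psi(z_1,z_2))\ge(h+1)/3$ if the binary cubic $\psi$ is not a cube.*

*Proof.* Take $\ell=x_1$ and put $C'=C_0|_{x_1=0}$. For general $\ell$, (1.1)(d) gives $\alpha_p(C')\ge h/3$ for $p\ne0$, so $C'$ is good. For smooth $C_0$ we have $\dim\operatorname{Sing}C'\le1$, because $\partial_1C_0$ vanishes on $\operatorname{Sing}C'$ only at $0$. In both cases $\alpha(C')\ge(h-2)/3$. By (1.2) it suffices to examine the singular points $(p,z_0)\ne0$.

(a) If $z_0\ne0$, the function is $C'+x_1u$ with $u$ a local coordinate. Its exponent is at least $1+\alpha(C')\ge(h+1)/3$.

If $z_0=0$, then $p\ne0$ is singular on $C_0$, so $\ell$ is general. When $x_1(p)\ne0$ the exponent is $\alpha_p(C_0)+1/d$. When $x_1(p)=0$, the substitution $(x_1,z)\mapsto(\epsilon^dx_1,z/\epsilon)$ degenerates the function to $C'+x_1z^d$. So the exponent is at least $\alpha_p(C')+1/d$.

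(b) By (a) we may assume $c\ne0$. If $z_0=0$, the exponent is $\alpha_p(C_0)+1/4$ when $x_1(p)\ne0$. When $x_1(p)=0$, restriction to $x_1=0$ bounds it below by $\alpha_p(C')+1/6$.

If $z_0\ne0$, put $\zeta=z^2$. The function $x_1\zeta^2+c\zeta^3$ has a non-degenerate critical point in $\zeta$, with value $c'x_1^3$. So the exponent is $1/2+\alpha_p(C_0+c'x_1^3)$. The last term is at least $(h-1)/3$. For general $\ell$ this follows by restricting to $x_1=0$ at the origin. For smooth $C_0$, the singular locus of $C_0+c'x_1^3$ meets $x_1=0$ only at $0$, and so has dimension at most $1$.

(c) The weights add up to $h/3+4/9$. Where $d\psi(z_0)\ne0$ the function is again $C'+x_1u$. Near a double root of $\psi$ it is $C_0+x_1u^2$, and (a) applies. If $z_0=0$, the argument of (a) gives at least $h/3+1/2$. Q.E.D.

**(3.3) Proposition.** *Let $j$ be an integer with $0\le j<2\sigma$, and put $\tau=\tau_{k+j}(C)$. Then*
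$$\tau\ge\theta(\sigma,j):=\Big(\Big\lfloor\frac{6\sigma}{2\sigma-j}\Big\rfloor-3\Big)\Lambda(\sigma+j-2).$$
*Moreover:*

*(a) If $(\sigma,j)=(1,1)$ and $h\ge1$, then $\tau\ge5$. If also $C_0$ is smooth, then $\tau\ge2h+3$.*

*(b) If $(\sigma,j)=(2,2)$ and $h\ge1$, then $\tau\ge11$.*

*(c) If $(\sigma,j)=(3,2)$, then $\tau\ge5$.*

*(d) If $k=3$, $j=1$ and $C=x^2y$, then $\tau\ge4$.*

*Proof.* Choose coordinates $(x,z)\in\mathbb C^h\times\mathbb C^\sigma$ with $C_0=C(x,0)$. Except in (d), we use the family $C(x,\epsilon z)$ and (1.4). It then suffices to find a linear space of the stated dimension whose non-zero elements $\varphi$ satisfy
$$\alpha(C_0+\varphi)\ge h/3+(2\sigma-j)/6 .$$

Let $4\le d\le6\sigma/(2\sigma-j)$. By (2.2) there is a space $W_d$ of forms of degree $d$ in $z$, of dimension $\Lambda(\sigma+j-2)$, whose non-zero elements have $\alpha\ge(2\sigma-j)/6$. Passing to leading forms and using (1.1)(c), we see that $\bigoplus W_d$ has the required property. This proves $\tau\ge\theta(\sigma,j)$. The same argument with (2.3)(c) proves (c).

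For (a), let $L$ be the span of a general $\ell$, or the space of all linear forms in $x$ if $C_0$ is smooth. For (b), let $U$ be a two-dimensional space of binary cubics containing no non-zero cube. We use respectively
$$\mathbb Cz^4\oplus Lz^3\oplus\mathbb Cz^5\oplus(Lz^4+\mathbb Cz^6),\qquad W_4\oplus\ell U\oplus W_5\oplus W_6 .$$
Give $x$ weight $1/3$. Give $z$ weight $1/4$, $2/9$, $1/5$ or $1/6$, according to the first non-zero component of $\varphi$. The lowest part of $C_0+\varphi$ is then $C_0$ plus that component, and (3.2) or (1.1)(c) applies.

For (d) we must bound the set where $\alpha<5/6$. Let $\psi(y,z)$ be the quartic part of $\varphi(0,y,z)$. For the weights $(3/8,1/4,1/4)$, the lowest part of $C+\varphi$ is $x^2y+\psi$. Its singular points with $x\ne0$ have Hessian of rank at least $2$. Those with $x=0$, $y\neq0$ have exponent $1/2+1/\mu$, where $\mu$ is the multiplicity of a root of $\psi$. By (1.2), $\alpha<5/6$ therefore forces $\psi$ to be a fourth power or a multiple of $y^2$.

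In the second case, the weights $(5/14,2/7,3/14)$ and (1.3) show that the coefficient of $y^2z^2$ or that of $xz^3$ vanishes. So $\varphi$ lies in one of three irreducible sets of codimension $3$. They contain $y^5+z^4$, $y^4+xz^3$ and $y^2z^2+z^5$ respectively, and $\alpha(C+\varphi)\ge5/6$ for these by (1.3). Q.E.D.

## 4. The codimension of the loci of large index

**(4.1) Theorem.** *For every $n$, the set $\{f\in P_{\ge2}(n):\gamma(f)>c\}$ has codimension at least $N$, where:*

| $c$ | $4$ | $33/8$ | $17/4$ | $5$ | $81/16$ | integer $m\ge6$ |
|---|---|---|---|---|---|---|
| $N$ | $13$ | $14$ | $15$ | $20$ | $21$ | $T(m+1)$ |

*Proof.* Quadratic parts of corank $k$ have codimension $T(k)$. Fix one of them and apply (1.4)(a) to the space of polynomials in the kernel variables. By (1.1)(c),$$\operatorname{codim}\{\gamma>c\}\ge\min_k\big(T(k)+\operatorname{codim}\{f\in P_{\ge3}(k):\gamma(f)>c\}\big).$$

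Put $m=\lfloor c\rfloor\ge4$. There is nothing to prove if $k>m$. Otherwise take a component, of codimension $e$, of the set on the right. Let $Y$ be the closure of the set of its cubic parts. Then $Y$ is irreducible and invariant, and $\gamma>c$ on $Y$. By (1.4)(b),
$$e\ge\operatorname{codim}Y+\tau_c(C)\qquad\text{for every }C\in Y. \tag{1}$$

*Case $k<m$.* Put $j=m-k\ge1$ and $J=j+1$. We prove
$$e\ge T(m+1)-T(k)=Jk+T(J). \tag{2}$$
Let $h,\sigma$ be the invariants of a general $C\in Y$. Since $m<\gamma(C)\le h+3\sigma$, we have $j<2\sigma$. We use (1), the inequality $\tau_c\ge\tau_m$, and (3.3).

Suppose $\sigma=1$, so that $j=1$ and we need $e\ge2k+3$. If $C_0$ is smooth, then $e\ge\Lambda(2)+2h+3=2k+4$. This covers $k=3$, since good binary cubics are smooth. In the other cases $\operatorname{codim}Y\ge2k-2$, by (2.3)(b) for $k=4$ and by (A.2) for $k\ge5$. Adding $\tau_m\ge5$ gives (2).

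Suppose $\sigma\ge2$. A general $(h+1)$-dimensional section of $C$ is not good. By (1.2) and (1.1)(d), the locus $\{\alpha_p(C)<(h+1)/3\}\subset\mathbb P^{k-1}$ meets a general linear space of codimension $\sigma-1$. So (2.1) applies, and gives
$$\operatorname{codim}Y\ge S(\sigma)+\tfrac12r\sigma(r+\sigma)+S(t)+\varepsilon,\qquad \rho=h-r,\quad \eta=r+2t+2-h\ge1. \tag{3}$$

By (A.4), this bound together with $\theta(\sigma,j)$ implies (2), except for the eight pairs below. Their bounds on $\operatorname{codim}Y$ come from (A.3), apart from the third, which comes from (2.2) and (A.1).

| $(\sigma,j)$ | $\operatorname{codim}Y\ge$ | $\tau_m\ge$ | $Jk+T(J)$ |
|---|---|---|---|
| $(2,1)$, $h\ge2$ | $2h+5$ | $2$ | $2h+7$ |
| $(2,2)$, $h\ge1$ | $3h+1$ | $11$ | $3h+12$ |
| $(2,3)$ | $4h-7$ | $27$ | $4h+18$ |
| $(3,1)$ | $3h+10$ | $0$ | $2h+9$ |
| $(3,2)$ | $3h+10$ | $5$ | $3h+15$ |
| $(3,3)$ | $4h+7$ | $15$ | $4h+22$ |
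| $(4,3)$ | $5h+18$ | $8$ | $4h+26$ |
| $(4,4)$ | $5h+18$ | $24$ | $5h+35$ |

Since $m\ge4$, two possibilities remain. If $(\sigma,j,h)=(2,2,0)$, then $e\ge4+9>12$. If $(\sigma,j,h)=(2,1,1)$, then $C$ is $x^3$ or $x^2y$ in suitable coordinates. We get $e\ge7+2$ or, by (3.3)(d), $e\ge5+4$. This proves (2).

*Case $k=m\ge6$.* By (A.2), $e\ge k+1$.

*Case $k=m=5$.* In (2.2) we have $r+2t\ge3$. The pair $(1,1)$ gives $3+\varepsilon=6$, the pair $(2,1)$ gives $5$, and the others give at least $7$. Hence $e\ge5$.

Suppose $\operatorname{codim}Y=5$. Then the set $Z$ in the proof of (2.1) is the closure of the whole irreducible family with corank $2$ and singular $\Gamma$. So $Y$ contains the cubic part of $F_{20}$. Since $\gamma(F_{20})\le81/16$, (1) gives $e\ge6$ for $c=81/16$.

*Case $k=m=4$.* Now $r+2t\ge2$, so $\operatorname{codim}Y\ge3$. This settles $c=4$. For the other two values of $c$ we may assume $\operatorname{codim}Y\le4$, so that $(r,t)$ is $(2,0)$ or $(1,1)$.

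If $(r,t)=(2,0)$, then $\operatorname{codim}Y=4$ and $Z$ consists of all $g$ of corank at least $2$. So $Y$ contains the cubic part of $F_{14}$. Since $\gamma(F_{14})\le17/4$, we get $e\ge5$ for $c=17/4$.

If $(r,t)=(1,1)$, give $(x_1,x_2,w)$ the weights $(1/2,1/2,1/4)$. The lowest part of a general $g\in Z$ is $Q(x)+w^2\ell(x)$. There are two subcases.

- If $\ell$ is isotropic or zero, then $\operatorname{codim}Y=4$ and $Z$ is the closure of the irreducible family of all such $g$. So $Y$ contains $C=zx_1x_2+x_1w^2+wx_2^2$. By (1.3), $\gamma(C+z^4)\le21/5$, and $e\ge5$ for $c=17/4$.
- Otherwise $Y$ contains $C=z(x_1^2+x_2^2)+x_1w^2$. By (1.3), $\gamma(C+az^4+bz^5)$ is at most $33/8$ if $a\ne0$, and at most $21/5$ if $a=0\ne b$. Thus $\tau_{33/8}(C)\ge1$ and $\tau_{17/4}(C)\ge2$.

In all cases $e\ge4$ for $c=33/8$ and $e\ge5$ for $c=17/4$. Q.E.D.

## 5. The case of real phases

**(5.1)** Let a real polynomial $f$ have a critical point of finite multiplicity at $0$, with $f(0)=0$. Then every exponent $a$ in the expansion of $\int e^{i\lambda f}\varphi\,dx$ satisfies $a\ge\alpha(f)$. This is Malgrange's comparison with integrals over vanishing cycles [7], together with his description of the Bernstein–Sato polynomial [8]; see [3, Chapters 11 and 13]. So the singularity index is at most $\gamma(f)/6$.

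For the opposite inequality, let $F$ be a real quasi-homogeneous polynomial of weight $1$, with weights $0<q_i\le1/2$ and no real critical point except $0$. Let $R$ be a smooth positive function of weight $1$ on $\mathbb R^n\setminus\{0\}$. The vector field
$$V=\frac{\sum R^{2q_i}(\partial_iF)\,\partial_i}{\sum R^{2q_i}(\partial_iF)^2}$$
satisfies $VF=1$, and its coefficients have weight at most $-1/2$.

Repeated integration by parts along $V$ outside a ball defines $\int e^{iF}\chi\,dx$ for every $\chi$ that is bounded with all its derivatives. This integral is continuous in $F$, and is continuous under bounded, locally smooth convergence of $\chi$. Let $I(F)$ be its value for $\chi=1$.

**(5.2) Lemma.** *Assume that $I(F)\ne0$ and that the part of weight less than $1$ of $\mathbb R[x]/(\partial F)$ has dimension $l+1$. Then $\beta_l\ge n/2-\sum q_i$.*

*Proof.* Let $1,e_1,\dots,e_l$ be a monomial basis of that part, and consider the family $F+\sum u_ie_i$. Let $\Phi$ be a polynomial map of bounded degree close to the identity. Send $(u,\Phi)$ to the Taylor terms of weight in $(0,1)$ of $(F+\sum u_ie_i)\circ\Phi$. This map vanishes at $(0,\mathrm{id})$ and is a submersion there. So every nearby family contains, up to a constant and a change of coordinates, a germ
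$$f=F'+(\text{terms of weight}>1),$$
with $F'$ of weight $1$ and close to $F$.

Put $f_\lambda(x)=\lambda f(\lambda^{-q_1}x_1,\dots,\lambda^{-q_n}x_n)$, and let $\varphi$ have small support. On the rescaled support we have, uniformly in $\lambda$,
$$|\partial^\nu f_\lambda|\le C_\nu R^{1-\sum q_i\nu_i},\qquad \sum R^{q_i}|\partial_if_\lambda|\ge R/C .$$
So the same integration by parts applies uniformly to the $f_\lambda$. Hence
$$\lambda^{\sum q_i}\int e^{i\lambda f}\varphi\,dx\longrightarrow\varphi(0)I(F'),$$
and $I(F')\ne0$ by continuity. Q.E.D.

**(5.3) Proposition.** *We have $\beta_{T(k)}\ge k/6$, $\beta_{13}\ge11/16$, $\beta_{14}\ge17/24$ and $\beta_{20}\ge27/32$.*

*Proof.* For $x_1^3+\dots+x_k^3$, the integral $I$ is a power of a non-zero Airy integral. The basis in (5.2) consists of the square-free monomials of degree at most $2$, so $l=T(k)$.

The polynomial $F_{14}$ has an isolated critical point. On the critical loci of $F_{13}$ and $F_{20}$ we have $x_1^2+x_2^2=0$ and the other variables vanish, so their only real critical point is $0$.

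In the table below, the third column counts the monomials of weight in $(0,1)$. The fourth counts the products $x^\nu\partial_iF$ of weight less than $1$. These are the partial derivatives and their products with variables of smaller weight than $x_i$, and they are linearly independent by inspection.

| $F$ | weights | monomials | products | $l$ |
|---|---|---|---|---|
| $F_{13}(z,w,x_1,x_2)$ | $(4,5,6,6)/16$ | 22 | 9 | 13 |
| $F_{14}(z,y,w,x)$ | $(6,8,8,9)/24$ | 23 | 9 | 14 |
| $F_{20}(z,w,y,x_1,x_2)$ | $(8,10,11,12,12)/32$ | 34 | 14 | 20 |

To compute $I(F)$, insert Gaussian factors and remove them successively, using
$$\int_0^\infty r^{a-1}e^{-(\epsilon-it)r^2}dr=\tfrac12\Gamma(\tfrac a2)(\epsilon-it)^{-a/2}\longrightarrow\tfrac12\Gamma(\tfrac a2)|t|^{-a/2}e^{i\pi a\operatorname{sgn}(t)/4}.$$
For $0<a<2$ the convergence is dominated by a multiple of the locally integrable function $|t|^{-a/2}$. At each step the remaining integrand is even in $t$, so the last factor may be replaced by $\cos(\pi a/4)>0$.

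- For $F_{20}$, integrate in $y$, then in $w$, then in polar coordinates in $(x_1,x_2)$. The values of $a$ are $1,\frac12,\frac74$.
- For $F_{13}$, integrate in $w$ and then in $(x_1,x_2)$. The values are $1,\frac32$.
- For $F_{14}$, split off two Airy integrals and integrate in $x$, with $a=1$.

We are left with a non-zero multiple of $\int_0^\infty z^{-b}e^{iz^4}dz$, where $b=\frac78,\frac34,\frac12$ respectively. This integral has absolute value $\frac14\Gamma(\frac{1-b}4)\ne0$. Now apply (5.2). Q.E.D.

**(5.4) Theorem.** *The numbers $\beta_l$ are those stated in the Introduction.*

*Proof.* For $l<10$ see [1, 3]. Let $l\ge10$. The lower bounds follow from (5.3), since $\beta_l$ is non-decreasing.

For the upper bounds, fix $n$. For large $D$, the jets in $P_{\ge2}(n)$ that do not determine a germ of finite multiplicity lie in an algebraic set of codimension greater than $l$ [13]. Take the least $c$ in (4.1) for which $N>l$. By Thom's transversality theorem, the $D$-jets at the critical points of a generic $l$-parameter family avoid both this algebraic set and $\{\gamma>c\}$. By (5.1), their indices are at most $c/6$. Q.E.D.

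**(5.5) Remark.** Adding squares to the phases of (5.3) shows that $\beta_l(n)=\beta_l$ whenever $10\le l<T(n+1)$.

## 6. Open questions

**(6.1) Question.** What is the exact value of $\beta_l(n)$ for $l\ge T(n+1)$? Is it always attained on a family defined by weights, as in (5.2)?

**(6.2) Question.** The exceptional values at $l=13,14,20$ come from cubic surfaces with an $A_3$ or $D_4$ point and from cubic threefolds with a $D_5$ point. These cubics are unstable in the sense of invariant theory. Can the instability stratification explain the list without a case analysis?

## Appendix A

**(A.1)** The first values of $\Lambda$ are as follows.

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $\Lambda(i)$ | 1 | 2 | 3 | 3 | 5 | 8 | 8 | 11 | 15 | 17 | 21 | 26 | 31 |

For non-negative integers we have $T(r)\ge4r-6$ and
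$$S(t)\ge\max(6t-8,\ 8t-14,\ 10t-20).$$
In particular $\Lambda(i)\ge4i-19$.

**(A.2) Lemma.** *In (2.2) with $d=3$, we have $\operatorname{codim}Y\ge k+1$ if $m=k\ge6$, and $\operatorname{codim}Y\ge2k-2$ if $m=k+1\ge6$.*

*Proof.* By (A.1), the bound $1+T(r)+S(t)$ suffices except in the following cases. In each of them $\varepsilon$ makes up the difference.

| $(k,m)$ | $(r,t)$ | bound $+\,\varepsilon$ |
|---|---|---|
| $(6,6)$ | $(2,1)$ | $5+4$ |
| $(8,8)$ | $(2,2)$ | $8+6$ |
| $(5,6)$ | $(2,1)$ | $5+3$ |
| $(6,7)$ | $(2,2)$; $(3,1)$ | $8+3$; $8+2$ |
| $(7,8)$ | $(2,2)$; $(3,2)$ | $8+6$; $11+3$ |
| $(8,9)$ | $(3,2)$ | $11+6$ |
| $(9,10)$ | $(4,2)$ | $15+6$ |
| $(10,11)$ | $(3,3)$ | $17+9$ |

Q.E.D.

**(A.3) Lemma.** *In the situation of (3), $\operatorname{codim}Y$ is at least:*

- *$3h+1$ if $\sigma=2$, and also $2h+5$ if moreover $h\ge2$;*
- *$\max(4h+7,3h+10)$ if $\sigma=3$;*
- *$5h+18$ if $\sigma=4$.*

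*Proof.* We have $r\le h\le r+2t+1$. Suppose first that $r\ge3$. By (A.1), the right side of (3) exceeds $3h+1$, $4h+7$, $5h+18$, for $\sigma=2,3,4$ respectively, by at least
$$r^2-r-8+\varepsilon,\qquad \tfrac12(3r^2+r)-15,\qquad 2r^2+3r-23 .$$
These are non-negative, except possibly for $\sigma=2$, $r=3$. In that case the exact difference is $6+S(t)-6t+3(\eta-1)+\varepsilon$. It could be negative only if $t\ge2$ and $\eta=1$, but then $\varepsilon\ge9$. The bounds $2h+5$ and $3h+10$ follow, because $h\ge3$ and $\operatorname{codim}Y\ge19$.

Suppose now that $r\le2$, so that $h\le7$. We obtain the following lower bounds.

| $h$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $\sigma=2$ | 4 | 5 | 9 | 11 | 14 | 16 | 19 | 25 |
| $\sigma=3$ | 10 | 13 | 16 | 20 | 26 | 29 | 32 | 41 |
| $\sigma=4$ | 20 | 26 | 30 | 34 | 43 | 48 | 51 | 63 |

The column $h=1$ is (2.3)(a), and the entry $9$ is (2.3)(b). The other entries come from (3). For $h=2$ we use only $r\ge1$. The minimizing pair $(r,t)$ is $(1,1)$ for $h=3,4$ and $(2,2)$ for $h=5,6,7$. Q.E.D.

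**(A.4) Lemma.** *In the situation of (3), let $1\le j<2\sigma$ and $J=j+1$. Then $\operatorname{codim}Y+\theta(\sigma,j)\ge Jk+T(J)$, unless $(\sigma,j)$ is one of the eight pairs tabulated in the proof of (4.1).*

*Proof.* Since $k=h+\sigma\le3r+1+\sigma$, it suffices to prove $\theta(\sigma,j)\ge E$, where
$$E=J(\sigma+1)+T(J)-S(\sigma)+M,\qquad M=\max_{r\in\mathbb Z_{\ge0}}\big(3Jr-\tfrac12r\sigma(r+\sigma)\big).$$
Both $E$ and $\theta$ are non-decreasing in $j$. We have $E\le0$ for $(\sigma,j)=(4,1),(5,3),(6,4)$. The remaining pairs with $\sigma\le6$ are as follows.

| $\sigma$ | 3 | 3 | 4 | 4 | 4 | 5 | 5 | 5 | 6 | 6 | 6 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $j$ | 4 | 5 | 2 | 5 | 6–7 | 4 | 5–6 | 7–9 | 5–6 | 7–9 | 10–11 |
| $E\le$ | 43 | 65 | 1 | 43 | 88 | 10 | 42 | 110 | 21 | 81 | 133 |
| $\theta\ge$ | 48 | 120 | 5 | 55 | 135 | 22 | 45 | 147 | 34 | 104 | 186 |

Let $\sigma\ge7$. If $J\le\sigma$, then $M=0$ and $E\le3T(\sigma)-S(\sigma)\le0$.

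If $\sigma<J\le2\sigma$, then $M\le\sigma\max(12-\sigma,0)^2/8<22$. Also $\theta\ge3\Lambda(\sigma+J-3)\ge12(\sigma+J)-93$. Hence
$$\theta-E\ge S(\sigma)+12(\sigma+J)-115-J(\sigma+1)-T(J).$$
The right side is concave in $J$. At $J=\sigma$ it is at least $24\sigma-115>0$. At $J=2\sigma$ it equals $S(\sigma)-4\sigma^2+33\sigma-115$, which is $4$ for $\sigma=7$ and increases with $\sigma$. Q.E.D.
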